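\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\tG}{\widetilde{\mathcal G}}
\newcommand{\supp}{\operatorname{supp}}
\let\phi=\varphi
\setlist[enumerate]{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Overtwisted contact manifolds are non-orderable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed overtwisted contact manifold, of any dimension, carries a contractible positive loop of contactomorphisms. This answers a question of Eliashberg and Polterovich. We also strengthen the open book criterion of Hedicke and Shelukhin: if the skeleton of a page is loose, possibly singular, then the contact Hofer norm is bounded on the whole universal cover of the contactomorphism group. Finally, we show that the ideal boundary of $W\times\C$ is non-orderable for every Liouville manifold $W$ of positive dimension.
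\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\xi)$ be a closed, connected, cooriented contact manifold of dimension $2n+1\geq 3$. We write $\G$ for the identity component of its contactomorphism group and $\tG$ for the universal cover of $\G$.

Eliashberg and Polterovich \cite{EP} compared elements of $\tG$ by means of non-negative isotopies. The manifold is {\bf orderable} if the resulting relation is a partial order, and this fails exactly when $\G$ contains a contractible positive loop. Eliashberg, Kim and Polterovich \cite{EKP} found such loops on the ideal boundary of $W\times\C^2$, for any Liouville manifold $W$.

Hedicke and Shelukhin \cite{HS} obtained many more examples by estimating the contact Hofer norm of \cite{She}. Their main theorem concerns the skeleton $L$ of a page of a Weinstein open book. If the page is subcritical, the norm is bounded on $\tG$. If $n\geq2$ and $L$ is a smooth loose Legendrian, it is bounded on the classes which end at a strict contactomorphism. Either bound implies non-orderability.

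No overtwisted manifold satisfies these hypotheses \cite[Remark 1.2]{HS}, and the orderability of overtwisted manifolds has been an open problem since \cite[Section 1.9]{EP}. Casals and Presas \cite{CP} constructed positive loops, not known to be contractible, on certain overtwisted $3$-manifolds. A weaker form of non-orderability follows from \cite{BEM,Liu}. Recently Hedicke \cite{Hed} gave the first non-orderable example, the overtwisted structure on $S^3$ with Hopf invariant $-1$, and announced work on further classes. To our knowledge this is the only case settled so far. Our main result settles all of them.

\begin{theorem}\label{thm:ot}
Every closed overtwisted contact manifold is non-orderable. Equivalently, every closed orderable contact manifold is tight.
\end{theorem}

Our second result removes the restrictions in the main theorem of \cite{HS}. Call the skeleton $L$ {\bf loose} if each of its $n$-dimensional strata has a loose chart which meets no other stratum. The condition is vacuous for subcritical pages, and for $n=1$ it holds only in that case.

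\begin{theorem}\label{thm:loose}
Suppose that $(M,\xi)$ is supported by a Weinstein open book and that the skeleton of a page, with respect to an ideal Giroux form, is loose. Then the contact Hofer norm of every contact form is bounded on $\tG$ and on $\G$. In particular $(M,\xi)$ is non-orderable.
\end{theorem}

This contains both parts of \cite[Theorem 1.1]{HS}, with no smoothness assumption on $L$ and no restriction to strict contactomorphisms. It also contains \cite[Theorem 1.16]{HS}, with no periodicity assumption on the Reeb flow. The skeleton is known to be loose for flexible pages \cite[Section 3]{CoM}. It is also loose for the trivial open book with a Weinstein page of dimension at least $4$, by \cite[Proposition 2.9]{CaM}; see the proof of \cite[Theorem 1.5]{HS}. Hence we obtain the following, whose first part was expected in \cite[Remark 1.6(ii)]{HS}.

\begin{cor}
The contact Hofer norm is bounded on $\tG$ if
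\begin{enumerate}
\item $(M,\xi)$ is supported by an open book with flexible pages and arbitrary monodromy, or
\item $(M,\xi)$ is the boundary of a subcritical Weinstein domain of dimension at least $6$.
\end{enumerate}
\end{cor}

The question of \cite{EKP} about $1$-stabilizations $W\times\C$ was answered in \cite{HS} for Weinstein manifolds $W$ of dimension at least $4$ and for $W=T^*S^1$. A separate short argument answers it in general.

\begin{theorem}\label{thm:stab}
Let $W$ be the completion of a connected Liouville domain of positive dimension. Then the ideal contact boundary of $W\times\C$ is non-orderable.
\end{theorem}

The new cases include the standard contact structures on $\#_k(S^1\times S^2)$ for $k\geq2$. The dimension assumption is necessary, since the circle is orderable.

\subsection{Outline of the proofs}

Call a closed set $A\subset M$ \emph{immaterial} if some positive isotopy is homotopic, with fixed endpoints, to an isotopy supported away from $A$. The name is borrowed from Uljarevi\'c \cite{Ulj}, who uses it for sets over which a contractible loop is positive. The bound of \cite{HS} on the complement of a skeleton shows that $M$ is non-orderable once a skeleton is immaterial. We have three ways of producing immaterial sets.

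First, one may add to an immaterial set a non-Legendrian submanifold of dimension at most $n$. This follows from a density statement for the Hofer norm (Proposition \ref{prop:dense}). Its proof is Usher's rigid locus argument \cite{Ush}, which was brought to contact geometry by Rosen and Zhang \cite{RZ}. See also \cite{DRS}, where closed non-Legendrians are shown to admit positive loops.

Second, an $h$-principle moves a sufficiently flexible Legendrian into any neighbourhood of a non-Legendrian perturbation of itself. Related uses of flexibility appear in \cite{CoM,DRS,Liu,Nak,dPN}. These two steps, with control of the norm, prove Theorem \ref{thm:loose}.

They cannot prove Theorem \ref{thm:ot}, because a skeleton meets every overtwisted disc. So we replace an overtwisted ball $\Delta\subset M$ by a standard one and take a skeleton $L$ of the \emph{new} contact structure. In the original structure $L$ has an overtwisted complement, and it is therefore immaterial.

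The third step adds $\Delta$ to $L$. An overtwisted region can be moved to arbitrarily many disjoint positions with uniformly bounded conformal factors. By Sikorav's trick \cite{Sik} (see also \cite{BIP}), a Reeb flow cut off around $\Delta$ then grows sublinearly in the Hofer norm (Proposition \ref{prop:sub}). Parallel copies of an overtwisted disc are used for a similar economy, in the Legendrian setting, by del Pino and Nakamura \cite{dPN}. Once $L\cup\Delta$ is immaterial, the open book of the new structure finishes the proof.

\subsection{Future directions}

We do not prove that the contact Hofer norm is bounded in the generality of Theorems \ref{thm:ot} and \ref{thm:stab}. Whether non-orderability always implies boundedness \cite[Question 1.14]{HS} is not decided here. Neither is the orderability of boundaries of flexible Weinstein domains.

\section{Background}

\subsection{The contact Hofer norm}

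Contactomorphisms are assumed to preserve the coorientation. Fix a contact form $\alpha$, and let $R_t\in\tG$ be the class of its Reeb flow up to time $t$. The Hamiltonian of a contact isotopy $f_t$ is given by $H_t\circ f_t=\alpha(\dot f_t)$. If $g^*\alpha=\kappa_g\alpha$, we put $g_*H=(\kappa_gH)\circ g^{-1}$. When $f_t$ and $g_t$ have Hamiltonians $H$ and $G$, the isotopies
\[
gf_tg^{-1},\qquad f_tg_t,\qquad f_t^{-1}g_t
\]
have Hamiltonians $g_*H$, $H+(f_t)_*G$ and $(f_t^{-1})_*(G-H)$. A Reeb-invariant Hamiltonian generates a flow which is strict, that is, preserves $\alpha$.

For $f\in\tG$, the {\bf contact Hofer norm} $|f|$ is the infimum of $\int_0^1\max|H_t|\,dt$ over the isotopies representing $f$. It is a pseudo-norm \cite{She}:
\begin{equation}\label{eq:norm}
|fg|\leq|f|+|g|,\qquad |f^{-1}|=|f|,\qquad |gfg^{-1}|\leq(\max\kappa_g)\,|f|.
\end{equation}
So it makes $\tG$ a topological group, and closures and density will refer to this topology. We often use the consequence $|f|\leq|gfg^{-1}|+2|g|$ for $f,g\in\tG$.

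For an open set $U\subset M$, let $\tG(U)\subset\tG$ be the subgroup of classes of isotopies compactly supported in $U$. By the fragmentation lemma \cite{Ban}, if $U=\bigcup U_i$ then $\tG(U)$ is generated by the subgroups $\tG(U_i)$.

\subsection{Orderability}

We write $f\preccurlyeq g$ if $f^{-1}g$ is represented by an isotopy with non-negative Hamiltonian. This relation is transitive and bi-invariant, and $H\leq G$ implies $f_1\preccurlyeq g_1$. A class is {\bf dominant} if it is represented by an isotopy with positive Hamiltonian. Thus $d$ is dominant if and only if $R_\epsilon\preccurlyeq d$ for some $\epsilon>0$. Conjugation by any contactomorphism preserves dominance. The manifold is non-orderable if and only if $1\in\tG$ is dominant \cite{EP}.

The next lemma is a form of \cite[Theorem 2.2]{HS}.

\begin{lemma}\label{lem:dom}
If $R_s\preccurlyeq d$ and $|k|<s$, then $dk$ and $kd$ are dominant.
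\end{lemma}

\begin{proof}
Represent $k$ by an isotopy $k_t$ with $\int_0^1\max|H_t|\,dt<s$. Choose a smooth function $\sigma$ with $\sigma(0)=0$, $\sigma(1)=s$ and $\sigma'(t)>\max|H_t|$. The isotopy $R_{\sigma(t)}k_t$ has Hamiltonian $\sigma'(t)+H_t\circ R_{-\sigma(t)}>0$. So $R_sk$ is dominant, and hence so are $dk$ and its conjugate $kd$.
\end{proof}

\subsection{Open books and skeleta}\label{sec:ob}

Every closed contact manifold has a supporting open book with Weinstein pages \cite{Gir,BHH}. As in \cite{CoM,HS}, we use an ideal Giroux form to regard the pages as Weinstein manifolds of finite type.

The skeleton $L$ of a page is compact and connected. It is the disjoint union of the stable manifolds $e_1,\dots,e_N$ of the zeros of the Liouville field, which we call its {\bf strata}. Each is a connected isotropic submanifold, so has dimension at most $n$. We number them by increasing critical value, so that the sets
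\[
L_j=e_1\cup\dots\cup e_j,\qquad L_0=\emptyset,
\]
are closed. The strata have codimension at least $2$ in $M$, so $M\setminus L$ is connected.

\begin{lemma}[{\cite[Proposition 3.5]{CoM}, \cite[Lemmas 2.6, 2.7, Proposition 3.1]{HS}}]\label{lem:ob}
Let $L$ and $L_+$ be the skeleta of two different pages.
\begin{enumerate}
\item $L_+$ has arbitrarily small neighbourhoods $W_0\times(-\epsilon,\epsilon)$, where $(W_0,\lambda)$ is the interior of a Liouville domain and $\xi=\ker(dt+\lambda)$ on the closure. We call these {\bf slabs}.
\item For any neighbourhoods $O$ of $L$ and $U_+$ of $L_+$, there is a contactomorphism $\phi$ with $\phi(M\setminus U_+)\subset O$.
\item The contact Hofer norm is bounded on $\tG(M\setminus L)$.
\end{enumerate}
\end{lemma}

A {\bf Darboux ball} is the image of a contact embedding of a closed round ball in the standard $\R^{2n+1}$. By the \emph{contact disc theorem} \cite[Theorem 2.6.7]{Gei}, two such embeddings of a ball into a connected contact manifold differ by a compactly supported contact isotopy.

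\subsection{Overtwisted manifolds}

We use the following parts of the $h$-principle of Eliashberg and of Borman, Eliashberg and Murphy. Here ``relative to $A$'' means constant near $A$.

\begin{theorem}[{\cite{El}, \cite[Theorems 1.1, 1.2, Corollary 1.4]{BEM}}]\label{thm:bem}
Let $M$ be a closed manifold and $A\subset M$ a closed subset.
\begin{enumerate}
\item An almost contact structure which is contact near $A$ is homotopic, relative to $A$, to a contact structure. The latter can be taken overtwisted in $M\setminus A$ if $A\neq M$.
\item Let $M\setminus A$ be connected. Suppose that two contact structures agree near $A$ and near an overtwisted disc $D\subset M\setminus A$, and are homotopic as almost contact structures relative to $A\cup D$. Then one is mapped to the other by a diffeomorphism which is the identity near $A$.
\item Every contact structure on $\R^{2n+1}$ embeds into every overtwisted contact manifold of dimension $2n+1$.
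\end{enumerate}
\end{theorem}

Part (ii) includes an application of Gray stability. In (iii) the formal condition of \cite{BEM} is automatic, since $\R^{2n+1}$ is contractible.

Our model overtwisted manifold is
\[
E=\R^3\times\C^{n-1},\qquad \alpha_E=\cos(r^2)\,dz+\sin(r^2)\,d\theta+\lambda_{\rm st},
\]
where $(r,\theta,z)$ are cylindrical coordinates and $\lambda_{\rm st}=\frac12\sum(x_i\,dy_i-y_i\,dx_i)$. For $n=1$ it contains the overtwisted disc $\{z=0,\ r^2\leq\pi\}$. For $n\geq2$ it is overtwisted by \cite[Theorem 1.1]{CMP}.

\subsection{Loose Legendrians}\label{sec:loose}

Let $n\geq2$. A {\bf loose chart} for a Legendrian $\Lambda$ is the interior of a contactly embedded compact box, centred at $0$ in the standard $\R^{2n+1}$, which meets $\Lambda$ in the product of a zigzag with a sufficiently large Lagrangian disc \cite{Mur}, \cite[Section 7.7]{CE}. The size condition is open. So a loose chart $U$ contains a smaller one $U'$ whose closure misses some point of $\Lambda\cap U$.

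\begin{theorem}[\cite{Mur}]\label{thm:murphy}
With this notation, let $F_t$ be a smooth isotopy compactly supported in a ball $B\subset U\setminus\overline{U'}$. For every neighbourhood $O$ of $F_1(\Lambda)$ there is a contact isotopy $g_t$, compactly supported in $U$, with $g_1(\Lambda)\subset O$.
\end{theorem}

This combines the two halves of Murphy's $h$-principle, in their relative forms. The embedding $F_1|_\Lambda$ is formally Legendrian. By the existence half it is $C^0$-approximated, relative to the complement of $B$, by a formally isotopic Legendrian $\Lambda'$. The formal isotopy from $\Lambda$ to $\Lambda'$ stays away from the loose chart $U'$. By the uniqueness half, applied in $U$, the two are Legendrian isotopic with compact support.

\section{Bounds on the contact Hofer norm}

\subsection{Domains which can be contracted}

The following lemma is the argument of \cite[Proposition 3.1]{HS}, with the constant recorded.

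\begin{lemma}\label{lem:contract}
Let $\beta$ be a contact form on an open set $U\subset M$, with $\alpha=u\beta$ and $0<u\leq C$. Let $X$ be a vector field on $U$ whose flow $\psi_s$ exists for all $s\geq0$, with $\mathcal L_X\beta=-\beta$ and $|\beta(X)|\leq b$. Then $|f|\leq 2Cb$ for all $f\in\tG(U)$.
\end{lemma}

\begin{proof}
The function $h=\beta(X)$ satisfies $h\circ\psi_s=e^{-s}h$. Represent $f$ by an isotopy supported in a compact set $K\subset U$. Choose a compactly supported function $\sigma\colon U\to[0,1]$ equal to $1$ near $K$. The Hamiltonian $(\sigma\circ\psi_s^{-1})h$, taken with respect to $\beta$, generates an isotopy $g_s$ which agrees with $\psi_s$ near $K$. Moreover $|g_s|\leq\int_0^\infty Cbe^{-t}dt=Cb$. Conjugation by $g_s$ multiplies the supremum of the $\beta$-Hamiltonian of $f$ by $e^{-s}$. So $|g_sfg_s^{-1}|\to0$, and $|f|\leq2Cb$.
\end{proof}

In particular the norm is bounded on $\tG(U)$ if $U$ is a slab or a loose chart. For a slab take $X=-t\partial_t-Z$, with $Z$ the Liouville field. For a loose chart take the generator of $(x,y,z)\mapsto(e^{-s/2}x,e^{-s/2}y,e^{-s}z)$.

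\subsection{A density result}

\begin{prop}\label{prop:dense}
Let $U\subset M$ be open. Let $S\subset U$ be a connected submanifold of dimension at most $n$ which is closed in $U$ and is not Legendrian. Then $\tG(U\setminus S)$ is dense in $\tG(U)$.
\end{prop}

\begin{proof}
Let $\mathcal N$ be the closure of $\tG(U\setminus S)$ in $\tG(U)$. It is a subgroup. Let $\Sigma$ be the set of points of $U$ which have no neighbourhood $O\subset U$ with $\tG(O)\subset\mathcal N$. Then $\Sigma$ is a closed subset of $S$, and it is invariant under $\mathcal N$. By fragmentation it suffices to show that $\Sigma$ is empty.

Let $H$ be a compactly supported function on $U$ which vanishes on $S$. It is a uniform limit of compactly supported functions $H'$ which vanish near $S$. The isotopy $(\phi^H_t)^{-1}\phi^{H'}_t$ has Hamiltonian $((\phi^H_t)^{-1})_*(H'-H)$, and this tends to zero uniformly on bounded time intervals. So the flow of $H$ lies in $\mathcal N$, and it preserves $\Sigma$.

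Let $x\in\Sigma$. For every such $H$ the trajectory of $x$ stays in $S$, so $X_H(x)\in T_xS$. Since $H(x)=0$, the vector $X_H(x)$ lies in $\xi_x$ and is $d\alpha$-dual to $-dH|_{\xi_x}$. As $H$ varies, these vectors fill the symplectic orthogonal of $T_xS\cap\xi_x$ in $\xi_x$. That space has dimension at least $n$ and lies in $T_xS$. Hence it equals $T_xS$, which is therefore a Lagrangian subspace of $\xi_x$.

Choose $H_1,\dots,H_n$ such that the vectors $X_{H_i}(x)$ form a basis of $T_xS$. The map $(t_1,\dots,t_n)\mapsto\phi^{H_1}_{t_1}\cdots\phi^{H_n}_{t_n}(x)$ takes values in $\Sigma$ and is a local diffeomorphism to $S$ at the origin. Thus $\Sigma$ is open and closed in $S$, and $S$ is Legendrian along $\Sigma$. By the assumptions on $S$, the set $\Sigma$ is empty.
\end{proof}

\subsection{Sublinear growth in an overtwisted region}

\begin{lemma}\label{lem:copies}
Let $P\subset E$ be compact. There is a compact set $P^+\subset E$ with the following property. For every $m\geq1$ there are contactomorphisms $c_1,\dots,c_m$ of $E$, each contact isotopic to the identity, such that the sets $c_j(P)$ are pairwise disjoint subsets of $P^+$ and $c_j^*\alpha_E=\kappa\alpha_E$ with $0<\kappa\leq1$.
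\end{lemma}

\begin{proof}
For $t\in(0,1]$ and $s\in\R$ put $\kappa_t(s)=(t^{-2}\cos^2s+\sin^2s)^{-1/2}\leq1$. Define $\nu_t(s)$ by $|\nu_t(s)-s|<\pi/2$ and
\[
\bigl(t\cos\nu_t(s),\ \sin\nu_t(s)\bigr)=\kappa_t(s)\,(\cos s,\ \sin s).
\]
Then $\nu_t$ is an increasing diffeomorphism of $\R$ fixing $0$, and $\nu_1$ is the identity. Hence
\[
C_t(r,\theta,z,w)=\Bigl(\sqrt{\nu_t(r^2)},\ \theta,\ tz,\ \sqrt{\kappa_t(r^2)}\,w\Bigr)
\]
is a smooth family of diffeomorphisms of $E$, with $C_1$ the identity. Smoothness on the axis holds because $\nu_t(s)/s$ is smooth and positive. The form $\lambda_{\rm st}$ pulls back to $\kappa\lambda_{\rm st}$ under $w\mapsto\sqrt\kappa\,w$, for any positive function $\kappa$. So $C_t^*\alpha_E=\kappa_t(r^2)\,\alpha_E$.

Choose $a$ with $P\subset\{r^2\leq a,\ |z|<a,\ |w|\leq a\}$. Let $c_j$ be $C_{1/m}$ followed by the translation $z\mapsto z+2aj/m$, which preserves $\alpha_E$. The sets $c_j(P)$ lie in the disjoint regions $\{|z-2aj/m|<a/m\}$. They all lie in $P^+=\{r^2\leq a+2,\ |z|\leq3a,\ |w|\leq a\}$.
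\end{proof}

\begin{prop}\label{prop:sub}
Suppose that $E$ is contactly embedded in $M$. Let $\alpha$ be any contact form on $M$, and let $\chi\colon M\to[0,1]$ be invariant under its Reeb flow, with $\supp\chi\subset E$. Then the flow $f_t\in\tG$ of $\chi$ satisfies $|f_t|/t\to0$ as $t\to\infty$.
\end{prop}

\begin{proof}
Put $P=\supp\chi$ and fix $m$. Cutting off the isotopies of Lemma \ref{lem:copies}, we obtain $h_1,\dots,h_m\in\tG$ whose endpoints agree with $c_1,\dots,c_m$ on $P$. The forms $\alpha$ and $\alpha_E$ are comparable on the compact set $P\cup P^+$. So $\kappa_{h_j}\leq K$ on $P$, where $K$ does not depend on $j$ or $m$.

The functions $(h_j)_*\chi$ have disjoint supports and are bounded by $K$. The flow of their sum is
\[
\Phi_t=(h_1f_th_1^{-1})\cdots(h_mf_th_m^{-1}),
\]
and therefore $|\Phi_t|\leq Kt$. On the other hand, a telescoping product gives
\[
\Phi_t\,f_{-mt}=\prod_{j=1}^m\bigl(f_{(j-1)t}\,h_j\,f_{(j-1)t}^{-1}\bigr)\bigl(f_{jt}\,h_j^{-1}\,f_{jt}^{-1}\bigr).
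\]
The flow of $\chi$ is strict, so by \eqref{eq:norm} the right-hand side has norm at most $2\sum_j|h_j|$. Hence $|f_{mt}|\leq Kt+2\sum_j|h_j|$, and $\limsup_{t\to\infty}|f_t|/t\leq K/m$. Now let $m\to\infty$.
\end{proof}

\subsection{Immaterial sets}

A closed set $A\subset M$ is {\bf immaterial} if $\tG(M\setminus A)$ contains a dominant class. The empty set is immaterial. The notion is invariant under all contactomorphisms and does not depend on the contact form. We call an open set immaterial if all its compact subsets are. Every closed immaterial set has an immaterial open neighbourhood, namely the complement of the support of a suitable isotopy.

\begin{lemma}\label{lem:imm}
Let $A\subset M$ be closed and immaterial.
\begin{enumerate}
\item If the contact Hofer norm is bounded on $\tG(M\setminus A)$, then $M$ is non-orderable.
\item If $S$ satisfies the assumptions of Proposition \ref{prop:dense} for $U=M\setminus A$, then $A\cup S$ is immaterial.
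\item If $A$ is the disjoint union of two compact connected sets, then $A$ has a connected immaterial open neighbourhood.
\item Let $\chi$ be as in Proposition \ref{prop:sub}, with $A\cap\supp\chi=\emptyset$. If $\chi=1$ near a closed set $\Delta$, then $A\cup\Delta$ is immaterial.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $d\in\tG(M\setminus A)$ and $\epsilon>0$ with $R_\epsilon\preccurlyeq d$.

(i) We have $R_{N\epsilon}\preccurlyeq d^N$, and $|d^{-N}|<N\epsilon$ for large $N$. By Lemma \ref{lem:dom}, the class $1=d^Nd^{-N}$ is dominant.

(ii) By Proposition \ref{prop:dense} there is $k$ with $|k|<\epsilon$ and $kd\in\tG(M\setminus(A\cup S))$. By Lemma \ref{lem:dom}, $kd$ is dominant.

(iii) Join the two sets by a shortest geodesic for some Riemannian metric. Its interior $S$ is an embedded arc which is closed in $M\setminus A$. After a perturbation near its midpoint, $S$ is not Legendrian. By (ii) the connected set $A\cup S$ is immaterial. Take the component containing it of an immaterial open neighbourhood.

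(iv) Represent $d$ by an isotopy with Hamiltonian $G_t$, supported in a compact set $K\subset M\setminus A$. Choose $H\colon M\to[0,1]$ which vanishes near $A$ and equals $1$ near $K\cup\supp\chi$. Let $\phi_t$ be its flow. For large $T$ we have $G_t\leq TH$, so $d\preccurlyeq\phi_T$. Thus $R_{N\epsilon}\preccurlyeq\phi_{NT}$ for all $N\geq1$. By Proposition \ref{prop:sub}, $|f_{-NT}|<N\epsilon$ for large $N$. So $\phi_{NT}f_{-NT}$ is dominant by Lemma \ref{lem:dom}.

The set $\supp\chi$ is Reeb-invariant and $H=1$ near it. So $\phi_t$ agrees with the Reeb flow near $\supp\chi$, and $(\phi_t)_*\chi=\chi$. The isotopy $\phi_tf_{-t}$ therefore has Hamiltonian $H-\chi$, which vanishes near $A\cup\Delta$.
\end{proof}

\begin{remark}
Lemmas \ref{lem:ob}(iii) and \ref{lem:imm}(i) give an exact criterion: $M$ is non-orderable if and only if the skeleton of a page is immaterial.
\end{remark}

\subsection{Proof of Theorem \ref{thm:ot}}

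We need one standard consequence of the $h$-principle.

\begin{lemma}\label{lem:engulf}
Let $A\subset M$ be compact with connected complement, and let $O\subset M$ be open and connected. Let $D\subset O\setminus A$ be an overtwisted disc. Suppose that there is a smooth isotopy $F_t$ of $M$, fixed near $D$, with $F_1(A)\subset O$. Then there is a contactomorphism $g$ with $g(A)\subset O$.
\end{lemma}

\begin{proof}
Put $A'=F_1(A)$ and $\xi_t=(F_t)_*\xi$. For a function $u\colon M\to[0,1]$, let $\xi_u$ be the almost contact structure which equals $\xi_{u(x)}$ at each point $x$. All these structures agree near $D$.

Choose $u$ supported in $O$ and equal to $1$ near $A'$. Then $\xi_u$ is contact near $A'\cup D\cup(M\setminus O)$. By Theorem \ref{thm:bem}(i) it is homotopic, relative to this set, to a contact structure $\eta$. Interpolating linearly from $u$ to $1$ shows that $\eta$ is homotopic to $\xi_1$ relative to $A'\cup D$. Interpolating from $u$ to $0$ shows that $\eta$ is homotopic to $\xi$ relative to $(M\setminus O)\cup D$.

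The sets $M\setminus A'$ and $O$ are connected. So Theorem \ref{thm:bem}(ii) gives diffeomorphisms $G'$ and $G''$ with $G'_*\xi_1=\eta$ and $G''_*\eta=\xi$, where $G'$ is the identity on $A'$ and $G''$ is the identity outside $O$. The contactomorphism $g=G''G'F_1$ maps $A$ to $G''(A')\subset O$.
\end{proof}

Now let $(M,\xi)$ be closed and overtwisted. Immateriality will always refer to $\xi$.

\medskip\noindent\emph{Step 1: an overtwisted ball in a Reeb-invariant region.}
In the standard $\R^{2n+1}$ choose a closed transverse curve. It has a bounded neighbourhood $T=S^1\times B^{2n}$ on which the contact structure is $\ker(d\vartheta+\lambda_{\rm st})$. Let $\chi\colon T\to[0,1]$ be a compactly supported function of the radius in $B^{2n}$ which equals $1$ near the curve. Choose a small Darboux ball $\Delta$ near which $\chi=1$, and a large round ball $\mathbb B$ containing $\overline T$ in its interior.

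By Theorem \ref{thm:bem}(i), we can change the contact structure on a compact subset of the interior of $\Delta$ so that this interior contains an overtwisted disc $D$. By Theorem \ref{thm:bem}(iii), the modified $\R^{2n+1}$ embeds into $E$, and $E$ embeds into $(M,\xi)$. We thus regard
\[
D\subset\Delta\subset T\subset\mathbb B\subset E\subset M .
\]
Choose a contact form $\alpha$ for $\xi$ which equals $d\vartheta+\lambda_{\rm st}$ near $\supp\chi\setminus\operatorname{int}\Delta$. Wherever $d\chi\neq0$, its Reeb field is $\partial_\vartheta$. So $\chi$ satisfies the assumptions of Proposition \ref{prop:sub}.

\medskip\noindent\emph{Step 2: an auxiliary open book.}
Let $\xi_0$ be the contact structure on $M$ obtained by restoring the standard structure on $\Delta$. It agrees with $\xi$ outside a compact subset of $\operatorname{int}\Delta$, and $\Delta$ and $\mathbb B$ are Darboux balls for it.

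Choose a Weinstein open book supporting $\xi_0$. Let $L$ and $L_+$ be the skeleta of two different pages, and let $U_+$ be a small slab around $L_+$. By the contact disc theorem, $\mathbb B$ can be moved into the complement of $L\cup\overline{U_+}$. Moving the open book instead, we may assume that
\[
(L\cup\overline{U_+})\cap\mathbb B=\emptyset .
\]
In particular $\xi=\xi_0$ near $\overline{U_+}$. By Lemma \ref{lem:contract}, the contact Hofer norm of $(M,\xi)$ is bounded on $\tG(U_+)$.

\medskip\noindent\emph{Step 3: $L$ is immaterial.}
Choose a smooth isotopy $F_t$, supported in $M\setminus\mathbb B$, such that none of the submanifolds $F_1(e_j)$ is Legendrian. For this it is enough to tilt the tangent space of each $n$-dimensional stratum at one point.

Lemma \ref{lem:imm}(iv), with $A=\emptyset$, shows that $\Delta$ is immaterial. The submanifold $F_1(e_j)$ is closed in the complement of $\Delta\cup F_1(L_{j-1})$. So Lemma \ref{lem:imm}(ii), applied for $j=1,\dots,N$, shows that $\Delta\cup F_1(L)$ is immaterial. By Lemma \ref{lem:imm}(iii), this set lies in a connected immaterial open set $O$. Since $D\subset O\setminus L$, Lemma \ref{lem:engulf} gives a contactomorphism $g$ of $(M,\xi)$ with $g(L)\subset O$. Hence $L$ is immaterial.

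\medskip\noindent\emph{Step 4: $M\setminus U_+$ is immaterial.}
The set $L$ is disjoint from $\supp\chi$. So $L\cup\Delta$ is immaterial by Lemma \ref{lem:imm}(iv). By Lemma \ref{lem:imm}(iii) it lies in a connected immaterial open set $O'$.

Lemma \ref{lem:ob}(ii) gives a contactomorphism $\phi$ of $(M,\xi_0)$ with $\phi(M\setminus U_+)\subset O'$. In particular the inclusion of $\Delta$ and the map $\phi|_\Delta$ are two embeddings of a standard ball into the connected contact manifold $(O',\xi_0)$. By the contact disc theorem, there is a contactomorphism $\psi$ of $\xi_0$, compactly supported in $O'$, such that $h=\psi\phi$ is the identity on $\Delta$.

The map $h$ preserves $\xi_0$ and is the identity where $\xi$ and $\xi_0$ differ. So it is a contactomorphism of $(M,\xi)$. It maps $M\setminus U_+$ into $O'$, and therefore $M\setminus U_+$ is immaterial.

\medskip
By Step 2 the norm is bounded on $\tG(U_+)$. Lemma \ref{lem:imm}(i) now shows that $(M,\xi)$ is non-orderable. \qed

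\subsection{Proof of Theorem \ref{thm:loose}}

We show by downward induction on $j$ that
\[
b_j=\sup\{|f|: f\in\tG(M\setminus L_j)\}
\]
is finite. For $j=N$ this is Lemma \ref{lem:ob}(iii). Suppose that $b_j<\infty$. If $\dim e_j<n$, then $b_{j-1}=b_j$ by Proposition \ref{prop:dense}.

Now let $\dim e_j=n$, and let $U$ be a loose chart for $e_j$ disjoint from $L_{j-1}$. By Lemma \ref{lem:contract}, the norm is bounded on $\tG(U)$ by some $c$. Choose a smooth isotopy $F_t$ as in Theorem \ref{thm:murphy} such that $S=F_1(e_j)$ is not Legendrian.

Let $f\in\tG(M\setminus L_{j-1})$. By Proposition \ref{prop:dense} we can write $f=ka$, where $|k|\leq1$ and $a$ is represented by an isotopy supported in a compact set $K$ disjoint from $L_{j-1}\cup S$. By Theorem \ref{thm:murphy} there is $g\in\tG(U)$ whose endpoint maps $e_j$ into $M\setminus K$. Since $g$ fixes $L_{j-1}$, we have $g^{-1}ag\in\tG(M\setminus L_j)$. Although $g$ depends on $f$, its norm is at most $c$. Hence
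\[
|f|\leq|k|+2|g|+|g^{-1}ag|\leq1+2c+b_j ,
\]
which completes the induction.

The case $j=0$ is the bound on $\tG$, and the bound on $\G$ follows. Non-orderability is Lemma \ref{lem:imm}(i) with $A=\emptyset$. \qed

\subsection{Proof of Theorem \ref{thm:stab}}

We shorten the Reeb flow of a contact form for which the $\C$-factor is very thin. Let $V$ be the ideal boundary of $(W,\lambda)$. The complement of the skeleton is $(0,\infty)\times V$, with $\lambda=\rho\eta$ for a contact form $\eta$ on $V$. We set $\rho=0$ on the skeleton.

Write $x+iy=re^{i\theta}$ on $\C$. For $\epsilon>0$, equip $W\times\C$ with the Liouville form $\lambda+\epsilon r^2d\theta$. Up to contactomorphism, its ideal boundary $M$ does not depend on $\epsilon$. The hypersurfaces $\{r=1\}$ and $\{\rho=1\}$ give two charts covering $M$:
\[
(W\times S^1,\ \beta=\lambda+\epsilon\,d\theta),\qquad (V\times\C,\ \gamma=\eta+\epsilon r^2d\theta).
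\]
They are glued by $\rho=r^{-2}$, and $\beta=\rho\gamma$ on the overlap. Choose a smooth function $G(\rho)\geq1$ with $G=1$ for $\rho\leq1$ and $G=\rho$ for $\rho\geq2$. Then $\alpha=\beta/G$ extends to a contact form on $M$, with $\alpha/\beta\leq1$ and $\alpha/\gamma\leq2$. Let $\Omega=V\times\{r<2\}$. In the first chart this is the region $\{\rho>1/4\}$.

\medskip\noindent{\bf Claim.} \emph{Every $a\in\tG(\Omega)$ satisfies $|a|\leq36\epsilon$.}

\medskip
The vector field $2\partial_x-2\epsilon yR_\eta$, where $R_\eta$ is the Reeb field of $\eta$, preserves $\gamma$. Its $\gamma$-Hamiltonian is $-4\epsilon y$. Its flow preserves $\{|y|<2\}$, and in time $1$ it moves $\Omega$ into
\[
V\times\{x>0\}\subset U:=W\times(-\pi/2,\pi/2).
\]
Cutting off the Hamiltonian gives $g\in\tG$ with $|g|\leq16\epsilon$ and $gag^{-1}\in\tG(U)$. Apply Lemma \ref{lem:contract} to $U$, with $X=-Z-\theta\partial_\theta$, $C=1$ and $b=\epsilon\pi/2$. It gives $|gag^{-1}|\leq\pi\epsilon$. So $|a|\leq(32+\pi)\epsilon$, which proves the claim.

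\medskip
Put $W_1=\{\rho<1\}$, so that $\alpha=\beta$ on $W_1\times S^1$. A compactly supported Hamiltonian on $W_1$, regarded as a contact Hamiltonian on $W_1\times S^1$, generates a strict contact isotopy covering its Hamiltonian isotopy. This defines a homomorphism
\[
\ell\colon\widetilde{\mathrm{Ham}}_c(W_1)\to\tG .
\]
Choose a compactly supported function $\chi$ on $W_1$ which equals $1$ on $\{\rho\leq1/2\}$. Let $\phi\in\widetilde{\mathrm{Ham}}_c(W_1)$ be the class of its flow up to time $1$. The class $\ell(\phi)^{-1}R_1$ is generated by $1-\chi$, so it lies in $\tG(\Omega)$.

The manifold $W_1$ is connected and has positive dimension. So each of its points has a neighbourhood which is moved into $\{1/2<\rho<1\}$ by a compactly supported Hamiltonian isotopy. By Hamiltonian fragmentation \cite{Ban}, we can write
\[
\phi=\prod_{i=1}^m g_ia_ig_i^{-1}\qquad\text{in }\widetilde{\mathrm{Ham}}_c(W_1),
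\]
where each $a_i$ is generated by a Hamiltonian supported in $\{1/2<\rho<1\}$. This factorization does not involve $\epsilon$. Each $\ell(g_i)$ is strict, and each $\ell(a_i)$ lies in $\tG(\Omega)$. The claim and \eqref{eq:norm} give
\[
|R_1|\leq36(m+1)\epsilon .
\]
For small $\epsilon$ this is less than $1$. Then $1=R_1R_1^{-1}$ is dominant by Lemma \ref{lem:dom}, and $M$ is non-orderable. \qed

\begin{thebibliography}{99}

\bibitem{Ban} A.~Banyaga, \emph{The structure of classical diffeomorphism groups}, Kluwer, 1997.

\bibitem{BEM} M.~S.~Borman, Y.~Eliashberg and E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).

\bibitem{BHH} J.~Breen, K.~Honda and Y.~Huang, \emph{The Giroux correspondence in arbitrary dimensions}, arXiv:2307.02317.

\bibitem{BIP} D.~Burago, S.~Ivanov and L.~Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008).

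\bibitem{CaM} R.~Casals and E.~Murphy, \emph{Legendrian fronts for affine varieties}, Duke Math. J. 168 (2019).

\bibitem{CMP} R.~Casals, E.~Murphy and F.~Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. 32 (2019).

\bibitem{CP} R.~Casals and F.~Presas, \emph{On the strong orderability of overtwisted 3-folds}, Comment. Math. Helv. 91 (2016).

\bibitem{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc., 2012.

\bibitem{CoM} S.~Courte and P.~Massot, \emph{Contactomorphism groups and Legendrian flexibility}, arXiv:1803.07997.

\bibitem{dPN} \'A.~del Pino and L.~Nakamura, \emph{The size of an overtwisted disk}, arXiv:2610.35755.

\bibitem{DRS} G.~Dimitroglou Rizell and M.~Sullivan, \emph{$C^0$-limits of Legendrians and positive loops}, Compos. Math. 160 (2024).

\bibitem{El} Y.~Eliashberg, \emph{Classification of overtwisted contact structures on 3-manifolds}, Invent. Math. 98 (1989).

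\bibitem{EKP} Y.~Eliashberg, S.~S.~Kim and L.~Polterovich, \emph{Geometry of contact transformations and domains: orderability versus squeezing}, Geom. Topol. 10 (2006).

\bibitem{EP} Y.~Eliashberg and L.~Polterovich, \emph{Partially ordered groups and geometry of contact transformations}, Geom. Funct. Anal. 10 (2000).

\bibitem{Gei} H.~Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem{Gir} E.~Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM 2002, Vol.~II.

\bibitem{Hed} J.~Hedicke, \emph{A non-orderable overtwisted contact structure on the sphere}, arXiv:2608.12102.

\bibitem{HS} J.~Hedicke and E.~Shelukhin, \emph{Non-orderability and the contact Hofer norm}, arXiv:2411.19887.

\bibitem{Liu} G.~Liu, \emph{Positive loops of loose Legendrian embeddings and applications}, J. Symplectic Geom. 18 (2020).

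\bibitem{Mur} E.~Murphy, \emph{Loose Legendrian embeddings in high dimensional contact manifolds}, arXiv:1201.2245.

\bibitem{Nak} L.~Nakamura, \emph{Small energy isotopies of loose Legendrian submanifolds}, J. Symplectic Geom. 22 (2024).

\bibitem{RZ} D.~Rosen and J.~Zhang, \emph{Chekanov's dichotomy in contact topology}, Math. Res. Lett. 27 (2020).

\bibitem{She} E.~Shelukhin, \emph{The Hofer norm of a contactomorphism}, J. Symplectic Geom. 15 (2017).

\bibitem{Sik} J.-C.~Sikorav, \emph{Syst\`emes hamiltoniens et topologie symplectique}, ETS Editrice, Pisa, 1990.

\bibitem{Ulj} I.~Uljarevi\'c, \emph{A note on somewhere positive loops of contactomorphisms}, SIGMA 22 (2026), 051.

\bibitem{Ush} M.~Usher, \emph{Submanifolds and the Hofer norm}, J. Eur. Math. Soc. 16 (2014).

\end{thebibliography}

\end{document}
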